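\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Unimodular polynomials with large merit factor]{Polynomials with unimodular coefficients and almost linear merit factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Littlewood asked how small $\norm{f}_4^4-\norm{f}_2^4$ can be for a polynomial $f$ of degree $n-1$ with unimodular coefficients, where the norms are taken on the unit circle. The smallest values known for an infinite family were asymptotic to $(4/\pi^2)n^{3/2}$. We show that the minimum is at most $n^{1+o(1)}$. This answers a question of Schmidt, proves a conjecture of Mercer, and comes within a factor $n^{o(1)}$ of the bound that generalised Barker sequences would give. The same polynomials satisfy $\norm{f}_1\ge\sqrt n-n^{-1/2+o(1)}$.
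\end{abstract}

\maketitle

\section{Introduction}

Let $\norm{\cdot}_r$ be the $L^r$ norm with respect to normalised Lebesgue measure on the unit circle. If $f(z)=\sum_{k=0}^{n-1}a_kz^k$ has \emph{unimodular} coefficients, meaning that $\abs{a_k}=1$ for all $k$, then $\norm{f}_2=\sqrt n$ and
\begin{equation}\label{eq:energy}
\norm{f}_4^4-\norm{f}_2^4=2\sum_{m=1}^{n-1}\bigg|\sum_{k=0}^{n-m-1}a_k\overline{a_{k+m}}\bigg|^2 .
\end{equation}
The inner sums are the aperiodic autocorrelations of the coefficient sequence, and $n^2$ divided by~\eqref{eq:energy} is its \emph{merit factor}. The problem of making~\eqref{eq:energy} small goes back to Littlewood~\cite{L66},~\cite{L68}, who obtained the order $n^{3/2}$ from coefficients with quadratic phase.

Following an upper bound by Mercer~\cite{M13}, Schmidt~\cite{S13} proved that~\eqref{eq:energy} is asymptotic to $(2/\pi)n^{3/2}$ for Chu sequences and to $(4/\pi^2)n^{3/2}$ for Frank sequences. He asked whether the constant $4/\pi^2$ can be lowered (see also~\cite{S16}). Mercer~\cite{M16} conjectured that $o(n^{3/2})$ is attainable for all lengths with roots of unity as coefficients. Numerical optimisation does produce sequences far better than those of Frank and Chu~\cite{SHL}, but we know of no asymptotic improvement on Schmidt's result.

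Other flatness theorems do not supply one. The error term $O(n^{7/18+\epsilon})$ that Bombieri and Bourgain~\cite{BB} obtained for Kahane's ultraflat polynomials~\cite{K} bounds~\eqref{eq:energy} by $O(n^{16/9+2\epsilon})$. For coefficients $\pm1$, the bound $o(n^2)$ was announced recently~\cite{O}.

We shall lower the exponent from $3/2$ to $1+\epsilon$.

\begin{theorem}\label{thm:1}
For every $\epsilon>0$ and every sufficiently large $n$, there is a polynomial $f$ of degree $n-1$, all of whose coefficients are $n$th roots of unity, such that
\[
\norm{f}_4^4-\norm{f}_2^4\le n^{1+\epsilon}.
\]
\end{theorem}

Hence the limit $4/\pi^2$ in Schmidt's theorem can be replaced by $0$, Mercer's conjecture is true, and the best merit factor is at least $n^{1-o(1)}$. We deduce Theorem~\ref{thm:1} from the following result.

\begin{theorem}\label{thm:2}
For every $\epsilon>0$ and every sufficiently large $n$, there is a polynomial $f$ of degree $n-1$, all of whose coefficients are $n$th roots of unity, such that
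\[
\big\lVert\,\abs{f}-\sqrt n\,\big\rVert_2\le n^{\epsilon}.
\]
\end{theorem}

Expanding the square gives $\norm{f}_1\ge\sqrt n-\frac12n^{-1/2+2\epsilon}$, which improves Newman's bound $\sqrt n-O(1)$~\cite{N}.

A \emph{generalised Barker sequence}~\cite{GS} is a unimodular sequence for which every autocorrelation in~\eqref{eq:energy} has modulus at most $1$. Such sequences have been conjectured to exist for all lengths (see~\cite{M16}), and they would bound~\eqref{eq:energy} by $2(n-1)$. Theorem~\ref{thm:1} reaches this bound up to the factor $n^\epsilon$. We do not remove that factor. We also prove no lower bound, so the true order of the minimum remains open.

The construction runs as follows. A \emph{chirp}, that is, a function with quadratic phase, can be pictured as a segment in the time-frequency plane. We cover all times and all frequencies by a small number of chirps, which fade out smoothly at their ends. The resulting holes are filled by phase modulations, whose Fourier transforms are small and widely spread. A small perturbation $W$ of a unimodular function $E$ changes the modulus only to second order once the mirror image $-E^2\overline W$ has been added. This mirror image in turn needs a mirror image on the other side of the Fourier transform. If the slopes of the two mirrors are in the ratio $4:1$, then the second image is concentrated on a short interval. We give it modulus $1$ and store it in a gap between two chirps, which ends the process. A random arrangement of the chirps provides all the mirrors that are needed.

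Smoothed chirps were used by Beller and Newman~\cite{BN} and Kahane~\cite{K}. Producing a signal of constant modulus with a prescribed spectrum by stationary phase is a classical technique in radar~\cite{F}.

\section{Proof of Theorem~\ref{thm:1}}

Let $f$ be as in Theorem~\ref{thm:2} and put $S=\norm{f}_\infty$. By Bernstein's inequality, $\abs{f}\ge S/2$ on an arc of length $1/n$. If $S\ge4\sqrt n$, it follows that $(S/4)^2/(2\pi n)\le n^{2\epsilon}$. So $S\le 11n^{1/2+\epsilon}$ in every case, and
\[
\norm{f}_4^4-\norm{f}_2^4=\big\lVert\,\abs{f}^2-n\big\rVert_2^2\le(S+\sqrt n)^2n^{2\epsilon}\le144\,n^{1+4\epsilon}.
\]
Since $\epsilon$ is arbitrary, Theorem~\ref{thm:1} follows.

\section{Proof of Theorem~\ref{thm:2}}

\subsection{Notation and a reduction}

Fix a small $\delta>0$, let $n$ be large, and put
\[
T=\sqrt n,\qquad H=\lceil n^\delta\rceil .
\]
Implied constants may depend on $\delta$. We write $X\lesssim Y$ if $\abs{X}=O(H^AY)$ for some $A$ that is independent of both $n$ and $\delta$. Only finitely many such exponents need to be compared with $T$, and we take $\delta$ so small that $H^A=o(T)$ for these.

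A smooth function on an interval is \emph{tame} if it and each of its derivatives are $\lesssim1$. The exponent and the constant may depend on the order of the derivative. Cutoffs and partitions of unity at scale $H^{-A}$ are tame, and a tame function on an interval of length at least $H^{-A}$ has a tame extension to $\R$.

A function on $\R$ is \emph{negligible} if it is $\lesssim$ a sum of $\lesssim1$ functions of the form
\begin{equation}\label{eq:bump}
(T\ell)^{-1/2}\big(1+\abs{x-x_0}/\ell\big)^{-2},\qquad 1/T\le\ell\le T .
\end{equation}
An example is a function that is $\lesssim1/T$ and supported in an interval of length $O(T)$. We write $g\approx h$ on a set if $\abs{g-h}$ is bounded there by a negligible function. For functions of period $T$, the bound is the $T$-periodisation of a nonnegative negligible function.

Write $e(x)=e^{2\pi ix}$ and
\[
\wh g(\xi)=\int_\R g(x)e(-x\xi)\,dx,\qquad \wt g(\xi)=\sum_{m\in\Z}\wh g(\xi+mT).
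\]
We call $x$ \emph{time} and $\xi$ \emph{frequency}, and we also use the rescaled variables $t=x/T$ and $u=\xi/T$.

\begin{lemma}\label{lem:red}
To prove Theorem~\ref{thm:2}, it suffices to find, for each small $\delta$, a Schwartz function $B$ such that
\begin{equation}\label{eq:goal}
\abs{B}\approx\mathbf 1_{[0,T)}\ \text{ on }T^{-1}\Z
\qquad\text{and}\qquad
\abs{\wt B}\approx1\ \text{ on }\R .
\end{equation}
\end{lemma}

\begin{proof}
The squares of the values of~\eqref{eq:bump} on $T^{-1}\Z$ have sum $O(1)$. The periodisation of~\eqref{eq:bump} is $O((T\ell)^{-1/2})$ and has integral $O((\ell/T)^{1/2})$ over a period, so its square has integral $O(1/T)$.

Put $b(\theta)=\sum_{k\in\Z}B(k/T)e(-k\theta)$. By Poisson summation, $b(\theta)=T\wt B(T\theta)$, and so $\int_0^1(\abs{b}-T)^2\,d\theta\lesssim1$. For $0\le k<n$, let $a_k$ be an $n$th root of unity nearest to $B(k/T)$, and put $a_k=0$ otherwise. Then $\sum_k\abs{a_k-B(k/T)}^2\lesssim1$. By Parseval's identity, $f=\sum a_kz^k$ satisfies $\lVert\,\abs{f}-\sqrt n\,\rVert_2=O(H^A)$. Finally, choose $\delta<\epsilon/A$.
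\end{proof}

Multiplying a function $g$ by $e(Tx)$ changes neither its values on $T^{-1}\Z$ nor~$\wt g$. We may therefore read $u$ modulo $1$. For $l\in\Z/2\Z$, put
\[
P_l(x)=\tfrac12\big(1+(-1)^le(Tx/2)\big).
\]
Then $P_l(k/T)$ is $1$ if $k$ has parity $l$ and is $0$ otherwise, and
\begin{equation}\label{eq:parity}
\wh{P_lg}(\xi)=\tfrac12\wh g(\xi)+\tfrac12(-1)^l\,\wh g(\xi-T/2).
\end{equation}

\subsection{Stationary phase}

Let $\phi$ be real, let $\pm$ be the sign of $\phi''$, and let $\lambda\ge1$. We use the formula
\begin{equation}\label{eq:sp}
\int a(s)e\big(\lambda(ys-\phi(s))\big)\,ds
=\frac{a(s_y)\,e\big(\lambda(ys_y-\phi(s_y))\mp\frac18\big)}{\sqrt{\lambda\abs{\phi''(s_y)}}}+\mathcal E,
\qquad \phi'(s_y)=y,
\end{equation}
in two standard forms (see~\cite[Theorems~7.7.1 and~7.7.5]{H}).
\begin{itemize}
\item[(S1)] Suppose that $a$ and $\phi$ are tame on an interval of length $O(1)$, that $a$ is compactly supported in its interior, and that $1/\phi''\lesssim1$. Then $\mathcal E\lesssim\lambda^{-3/2}(1+\abs{y})^{-2}$. The main term is omitted if $s_y$ does not exist.
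\item[(S2)] Suppose that $a$, $\phi''$, $1/\phi''$, and each of their derivatives are $O(1)$ on $\R$, and interpret the integral as an improper one. If $a$ in the main term is replaced by $a+\sum_{1\le j<m}\lambda^{-j}L_ja$, then $\mathcal E=O_m(\lambda^{-m-1/2})$ uniformly in $y$. Here $L_ja$ is a polynomial in $a$, $1/\phi''$, and the derivatives of $a$ and $\phi''$. It is linear in $a$, and each of its terms contains a derivative of positive order of $a$ or of $\phi''$.
\end{itemize}
Both follow from the cited theorems on localising near $s_y$ and integrating by parts elsewhere. In (S1), only a fixed number of derivatives enter. Cutting the interval into $\lesssim1$ pieces and rescaling therefore shows that the loss is a fixed power of $H$.

We say that a function $g$ of time \emph{follows the line} $u=\kappa t+p$ \emph{with amplitude} $a$ if
\[
g(Tt)=a(t)\,e\big(T^2(\kappa t^2/2+pt)+T\gamma(t)\big)
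\]
for a real tame function $\gamma$. A function $G$ of frequency follows the line $t=\kappa' u+p'$ with amplitude $a$ if
\[
G(Tu)=a(u)\,e\big(-T^2(\kappa'u^2/2+p'u)-T\gamma(u)\big)
\]
for such a $\gamma$. Constant phases can be absorbed into $\gamma$. The next two lemmas remain true, with the same proofs, when time and frequency are interchanged.

\begin{lemma}\label{lem:line}
Let $\kappa\in\{\pm1,\pm\frac12,\pm\frac14\}$ and $p=O(1)$. Suppose that $g$ follows $u=\kappa t+p$ with a tame amplitude $a$ supported where $t=O(1)$. Then, up to a negligible error, $\wh g$ follows the same line with amplitude $\abs{\kappa}^{-1/2}a((u-p)/\kappa)$. Its phase is the one given by~\eqref{eq:sp}, and does not depend on $a$.
\end{lemma}

\begin{proof}
We have $\wh g(Tu)=T\int a(t)e(T^2(\phi(t)-ut))\,dt$, where $\phi(t)=\kappa t^2/2+pt+\gamma(t)/T$. Apply (S1) with $\lambda=T^2$. For $u=O(1)$, the stationary point $t^*$ is a tame function of $u$ that satisfies
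\[
t^*=\frac{u-p}{\kappa}-\frac{\gamma'(t^*)}{\kappa T}.
\]
The phase at this point is $-T^2(u-p)^2/(2\kappa)+T\gamma(t^*)+\gamma'(t^*)^2/(2\kappa)$, which has the required form. Replacing $t^*$ by $(u-p)/\kappa$ and $\phi''$ by $\kappa$ in the amplitude causes an error $\lesssim1/T$.
\end{proof}

The second lemma concerns a vertical line, in which case $g$ is concentrated on a short interval.

\begin{lemma}\label{lem:burst}
Let $I$ be a closed interval of length at most $1$. Suppose that $\Theta$ is real, that $\Theta$, $\log\abs{\Theta''}$, and a branch of $\log a$ are tame on $I$, and that $\abs{a}^2\le\abs{\Theta''}$. Let $\chi$ be tame and supported in the interior of $I$, with $\chi=1$ wherever $\abs{\Theta''}\ge1/T$. Define $g$ by
\begin{equation}\label{eq:wave}
\wh g(Tu)=T^{-1/2}\chi(u)a(u)\,e\big(-T^2t_0u-T\Theta(u)\big).
\end{equation}
Then $g\approx g^\circ$, where $g^\circ$ vanishes outside the interval $Tt_0+\Theta'(I)$ and
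\[
g^\circ(Tt_0+x)=\frac{a(u)}{\sqrt{\abs{\Theta''(u)}}}\,e\big(T(ux-\Theta(u))\mp\tfrac18\big)
\quad\text{for }x=\Theta'(u),\ u\in I .
\]
\end{lemma}

\begin{proof}
We may assume that $t_0=0$, so that
\[
g(x)=T^{1/2}\int\chi(u) a(u)\,e\big(T(ux-\Theta(u))\big)\,du .
\]
Choose a tame partition of unity $\sum_m\chi_m=1$ on $I$ with $\lesssim1$ terms, such that $\rho_m\le\abs{\Theta''}\le2\rho_m$ on an interval $I_m\subset I$ containing the support of $\chi_m$. Split $g$ and $g^\circ$ accordingly. Pick $u_m\in I_m$ and put $x_m=\Theta'(u_m)$. The functions
\[
\rho_m^{-1/2}\chi_ma\qquad\text{and}\qquad
\rho_m^{-1}\big(\Theta(u)-\Theta(u_m)-x_m(u-u_m)\big)
\]
are tame on $I_m$.

If $\rho_m\ge1/T$, then $\chi=1$ on $I_m$. By (S1) with $\lambda=T\rho_m$, the $m$th parts of $g$ and $g^\circ$ differ by $\lesssim(T\rho_m)^{-1}(1+\abs{x-x_m}/\rho_m)^{-2}$. This is negligible, with $\ell=\rho_m$.

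If $\rho_m<1/T$, then both parts are $\lesssim(1+T\abs{x-x_m})^{-2}$. This is immediate for $g^\circ$, and for $g$ it follows from two integrations by parts. So both are negligible, with $\ell=1/T$.
\end{proof}

\subsection{An arrangement of segments}

Put
\[
R=2H^4,\qquad N=2H^9,\qquad d=1/(4N),
\]
and let $M$ be the least positive integer with $2^M/M!\le1/n$. Note that $M=o(\log n)$. In this subsection only, $t$ and $u$ are measured in units of $d$. Thus $0\le t\le4N$ and $u\in\R/4N\Z$. We call $u+2N$ the \emph{antipode} of $u$.

We start with four segments, called \emph{arms}:
\[
u=\pm t/4\quad(0\le t\le4R),\qquad u=N\pm(t-4N)/4\quad(4N-4R\le t\le4N).
\]
An arm has \emph{parity} $0$ if its slope is positive, and parity $1$ otherwise. Its end with $t\in\{0,4N\}$ is its \emph{tip}, and the other end is its \emph{inner end}.

A \emph{block} is an interval $[4b,4b+4)\subset[4R,4N-4R)$ with $b\in\Z$. A \emph{band} is a set $[2c,2c+2)+2N\Z$ with $c\in\Z$ that is disjoint from $[-R,R)+N\Z$. There are $N-2R$ blocks and equally many bands. An \emph{arrangement} matches blocks bijectively with bands and gives each matched pair one of three kinds: \emph{fast}$+$, \emph{fast}$-$, or \emph{slow}. Each pair contributes two segments, indexed by $l=0,1$.
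\begin{itemize}
\item For the kind fast$\pm$, they are the diagonals of slope $\pm1$ of the squares
\[
[4b+2l,4b+2l+2]\times[2c+2Nl,2c+2Nl+2].
\]
\item For the kind slow, they are the diagonals of slope $1/4$ of the rectangles
\[
[4b,4b+4]\times[2c+l,2c+l+1],
\]
and the $l$th one has parity $l$.
\end{itemize}
A fast segment \emph{occupies} its times in both parities, and it occupies its frequencies. Every other segment occupies its times in its own parity, and it occupies its frequencies and their antipodes. Apart from endpoints, every time is occupied once in each parity and every frequency is occupied once.

Each end $(t_0,u_0)$ of a segment has $t_0\in2\Z$ and $u_0\in\Z$. Fast segments lie on lines $t=\pm u+p$ with $p\in2\Z$. The other segments lie on lines $u=\pm t/4+q$ with $q\in\Z$.

A frequency $u\notin\Z$ is \emph{good for} $t_0$ if the following conditions hold.
\begin{itemize}
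\item It is occupied by a fast segment of slope $+1$, say $t=u+p$.
\item The time $2(u+p)-t_0$ is occupied by two slow segments, which we call the \emph{last mirrors} of $u$.
\item For each last mirror, say $u=t/4+q$, the integer $u_1=2q+p-t_0/2$ is the lowest frequency of some slow segment, modulo $2N$.
\end{itemize}
A time $t\notin\Z$ is \emph{good for} $u_0$ if it is occupied by two segments that are not fast, and the following conditions hold for each of them, say $u=\pm t/4+q$.
\begin{itemize}
\item The frequency $\pm t/2+2q-u_0$ and its antipode are occupied by fast segments of slope $\pm1$, with the same sign. We call these \emph{last mirrors} of $t$.
\item If such a last mirror passes through the frequency in question at time $\tau$, then the even integer $t_1=2\tau-t$ is the earliest time of some fast segment.
\end{itemize}
These conditions, the last mirrors, and the numbers $u_1$ and $t_1$ do not change when $u$ or $t$ moves between two consecutive integers.

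\begin{lemma}\label{lem:arr}
For large $n$, there is an arrangement with the following properties for all $0<\eta<1/M$.
\begin{enumerate}
\item[(i)] For every end $(t_0,u_0)$ of a segment, there is an integer $k\in[1,N]$ such that $u_0+j(k+\eta)$ and its antipode are good for $t_0$ whenever $0<\abs{j}\le M$.
\item[(ii)] For every end $(t_0,u_0)$ of a fast or slow segment, there is an integer $k\in[1,N]$ such that $t_0+j(k+\eta)$ is good for $u_0$ whenever $0<\abs{j}\le M$.
\item[(iii)] For the inner end $(t_0,u_0)$ of an arm, both times $t_0\pm\eta$ are good for $u_0$, provided that the conditions attached to this arm itself are omitted.
\end{enumerate}
In each of the three statements, the last mirrors that arise from a given end are pairwise distinct.
\end{lemma}

\begin{proof}
Choose the matching uniformly at random, and choose the kinds independently and uniformly. Call blocks and bands \emph{sites}. To \emph{inspect} a site is to reveal its partner and its kind.

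We first express goodness in terms of trees of sites with prescribed kinds. For a frequency $u$ and its antipode, the root is the band containing $u$, which should be fast$+$. Its partner determines two adjacent blocks, which should be slow. The partner of each of these determines two adjacent bands, namely those containing the numbers $u_1$, which should be slow.

For a time $t$ in a block, the root is this block, which should be slow. Its partner determines two adjacent bands, which should be fast$+$. The partner of each of these determines two adjacent blocks, namely those containing the numbers $t_1$, which we ask to be fast$+$. If $t$ is occupied by arms, then the first step is absent. There are then two roots, the bands containing $\pm t/2-u_0$, which should be fast$\pm$.

In every case, if the partner has index $m$, then the two children have indices $2m+m_0$ and $2m+m_0+1$, where $m_0$ is known before the inspection. For bands these indices are read modulo $N$. If the children are to be bands, then they are indeed bands for all but $O(R)$ partners. If they are to be blocks, then they lie at times $2\tau-t$, where $\tau$ lies in the partner and $t\in[0,4N]$ is known. They are then indeed blocks for at least $N/2-O(R)$ partners.

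A \emph{trial} inspects the nodes of a family of such trees one at a time. A site is \emph{used} once it has appeared as a node or as a partner, in this or an earlier trial. The roots of a trial must be distinct unused sites. An inspection \emph{succeeds} if the kind is as prescribed, and the partner and any children are distinct, previously unused sites. The trial stops at the first failure.

Given the past, the partner of an inspected node is uniform among the sites of the other sort that are not yet matched. As long as $O(H^2)$ sites are used, an inspection therefore succeeds with conditional probability at least $\frac13(\frac12-o(1))\ge\frac17$.

To prove (i) or (ii) for one end, first inspect its block, if it has one. Then make $H$ trials, choosing $k$ afresh each time. Each trial has at most $14M$ nodes, so it succeeds with conditional probability at least $7^{-14M}\ge H^{-1/2}$. Altogether $O(MH)$ sites are used, and all the trials fail with probability at most $\exp(-H^{1/2})$. We must check that there is always a $k$ whose roots are distinct unused sites.

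In (i), the $j$th root fails to be an unused band only if $jk$ lies in one of $O(R)$ residue classes modulo $2N$. Two roots coincide only if $(j-j')k$ lies in one of $O(1)$ classes. This excludes $O(M^2R+M^3)<N$ values of $k\in[1,N]$.

In (ii), take $20\le k\le H^3$. The times $t_0+j(k+\eta)$ are at least $20$ apart and lie within $R$ of $t_0$. They can be occupied by arms only if $t_0$ lies within $R$ of the arms. With probability $1-O(R^2/N)=1-o(1)$, every block that close to the arms has its band at distance more than $4R$ from $N\Z$. In that case the frequencies $\pm t/2-u_0$, for the times $t$ occupied by arms, lie in bands, and these bands are distinct. Each root moves monotonically, by at least $1/2$ when $k$ increases by $1$. So the used sites exclude only $O(MH^2)=o(H^3)$ values of $k$.

There are $O(N)$ ends, so (i) and (ii) hold with probability $1-o(1)$.

For (iii), make a single trial for all four arms. Its roots are the first block, the last block, and four bands at $\pm3R$ and $N\pm3R$. Each of the two blocks serves two arms, and so has two pairs of children, at frequencies $2R$ apart. The same estimate for an inspection applies. The number of nodes is bounded, so (iii) holds with probability bounded away from zero.

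The last assertion follows because the nodes of a successful trial are distinct.
\end{proof}

\subsection{The chirps}

Fix an arrangement as in Lemma~\ref{lem:arr} and return to the original units. Each segment receives a time interval and a frequency interval, namely its projections multiplied by $T$, with two modifications. We remove a \emph{gap} from the beginning of the time interval of each fast segment. We also remove a gap from the bottom of the frequency interval of each slow segment, and from its antipode. The gaps have lengths $\lesssim1$, which will be specified later.

The subintervals of length $2H^2$ at the ends of the remaining time and frequency intervals are called \emph{zones}. There is no frequency zone at the tip of an arm. Put $w(s)=1/(1+e^{-s})$.

\begin{lemma}\label{lem:chirp}
Each segment carries a Schwartz function $g$ with the following properties. Here $B_0$ is the sum of $g$ over the fast segments and of $P_lg$ over the other segments, where $l$ is the parity.
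\begin{enumerate}
\item[(a)] Outside the time interval, $g\approx0$. Between the time zones, $g\approx E$, where $E$ follows the segment with amplitude $1$.
\item[(b)] On the time zone at an end $(t_0,u_0)$, we have $g(x)\approx r(x)e(Tu_0x+\alpha(x))$, where $-\frac14\le r<1$, and $\alpha$ and $\log(1-r)$ are real and tame. As a function of the position within the zone, $r$ does not depend on the gaps.
\item[(c)] On the frequency gaps, $\wt B_0\approx0$. Outside the frequency gaps, the frequency zones, and the antipodal copies of these, $\abs{\wt B_0}\approx1$. Between the frequency zones of a fast segment, $\wt B_0\approx F$, where $F$ follows the segment with amplitude $1$.
\item[(d)] On the frequency zone at an end $(t_0,u_0)$, we have $\wt B_0(\xi)\approx r(\xi)e(-Tt_0\xi+\alpha(\xi))$ with $\alpha$ real and tame. Here $r=w(s)$, where $Hs$ is the signed distance from the midpoint of the zone, measured inwards. If the segment has parity $l$, then $\wt B_0(\xi+T/2)\approx(-1)^l\wt B_0(\xi)$ on the zone.
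\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Fast and slow segments.} Let $\kappa$ be the slope, and let $\xi_1<\xi_2$ be the midpoints of the frequency zones. Take a real quadratic $\varphi$ whose derivative maps these points to the midpoints of the corresponding time zones. Then $\varphi''-1/\kappa\lesssim1/T$. Put
\[
F(\xi)=e(-\varphi(\xi)),\qquad E(x)=e\big(x\xi-\varphi(\xi)\mp\tfrac18\big)\quad\text{for }x=\varphi'(\xi),
\]
where $\pm$ is the sign of $\kappa$. Both functions follow the segment. Define
\[
\wh g(\xi)=\abs{\kappa}^{-1/2}\,w\Big(\frac{\xi-\xi_1}{H}\Big)w\Big(\frac{\xi_2-\xi}{H}\Big)F(\xi).
\]
By~\eqref{eq:parity}, this gives the contribution required in (c) and (d).

Apply (S2) with $\xi=Hs$ and $\lambda=H^2$, taking enough terms to make the error $O(n^{-10})$. For $\abs{x}\ge T^2$, use instead the bound $g(x)\lesssim T^{11}\abs{x}^{-10}$ obtained by integration by parts. This proves (a).

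On a time zone, replacing $\varphi''$ by $1/\kappa$ in the amplitude changes the amplitude by $\lesssim1/T$ and makes it independent of the gaps. Each derivative of $w$ of positive order is $w(1-w)$ times a polynomial in $w$. Up to a negligible error, the amplitude therefore has the form
\begin{equation}\label{eq:amp}
W=v\big(1+H^{-2}(1-v)Q\big),
\end{equation}
where $v=w(s)$, and $Q$ is bounded together with each of its derivatives in $s$. It follows that $\arg W$ is tame, and that $1-\abs{W}=(1-v)(1+H^{-2}Q_1)$ with $Q_1$ real and bounded in the same sense. Since $\log(1-v)$ is tame, (b) holds with $r=\abs{W}$.

\emph{A profile for the tips.} Put $G_0=\mu U$, where
\[
\mu(\xi)=(1+e^{-2\xi})^{-1/2},\qquad
U(\xi)=\frac{\sinh(\xi-i/2)}{\sinh(\xi+i/2)}\,e\big(-\tfrac12\xi^2\tanh\xi\big).
\]
For real $\xi$ we have
\begin{equation}\label{eq:fold}
\mu(\xi)^2+\mu(-\xi)^2=1,\qquad\abs{U(\xi)}=1,\qquad U(-\xi)=\overline{U(\xi)}.
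\end{equation}
Define $g_0(x)=\int G_0(\xi)e(x\xi)\,d\xi$ as an improper integral. In the strip $-1\le\operatorname{Im}\xi\le0$, the only singularity of $G_0$ is a simple pole at $-i/2$. Moreover, $G_0$ decays exponentially along the horizontal lines of this strip below the real axis. Moving the contour shows that $g_0$ is real analytic and that
\[
g_0(x)=Ce^{\pi x}+O(e^{2\pi x})\quad\text{as }x\to-\infty,\qquad C\ne0 .
\]
This estimate may be differentiated any number of times.

Next, $G_0(\xi)-e^{-i}e(-\xi^2/2)$ is the sum of a Schwartz function and a constant multiple of $e(-\xi^2/2)$ cut off smoothly to $\xi\le0$. Integration by parts shows that $g_0(x)-e^{-i}e(x^2/2-\frac18)$ and all its derivatives decay rapidly as $x\to+\infty$.

Thus $g_0$ is bounded and has finitely many real zeros, each of finite order. Hence $g_0=r_0e(\alpha_0)$, where $r_0$ and $\alpha_0$ are smooth and real, with derivatives of polynomial growth. The function $r_0$ may change sign, and we take it to be positive near $+\infty$. Fix $K\ge16\sup\abs{g_0}$, and note that $K\ge16$.

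\emph{The arms.} Consider the arm $u=t/4$, and let $\xi_2$ be the midpoint of its frequency zone. Fix a smooth function $\Phi$ with $\Phi''>4$ everywhere, $\Phi(s)=K^2s^2/2$ for $s\le1$, and $\Phi''(s)=4+e^{-s}$ for $s\ge2$. Now add to $\Phi''$ a multiple of a fixed bump function, rescaled to the middle third of $[0,\xi_2/H]$. Choose the multiple so that $H^2+H\Phi'(\xi_2/H)$ is the midpoint of the time zone at the inner end. The height of this bump is $\lesssim1/T$. Let $\Psi$ be the odd function that equals $\Phi(s)-K^2s^2/2$ for $s\ge0$, and define
\[
\wh{g_1}(\xi)=2G_0(K\xi)\,e\big(-H^2\Psi(\xi/H)\big)\,w_+(\xi),\qquad w_\pm(\xi)=w\Big(\frac{\xi_2\mp\xi}{H}\Big).
\]
With $g(x)=g_1(x-H^2)$, the four arms carry
\[
g(x),\qquad i\,\overline{g(x)},\qquad e(Tx/4)\,g(T-x),\qquad i\,e(Tx/4)\,\overline{g(T-x)} .
\]
By~\eqref{eq:parity} and~\eqref{eq:fold}, the first two arms contribute to $\wt B_0$, at $\xi$ and at $\xi+T/2$, a unimodular function times
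\[
\mu(K\xi)w_+(\xi)\pm i\,\mu(-K\xi)w_-(\xi),
\]
up to a negligible error. This has modulus $\approx1$ between the two frequency zones. On each zone, one of the two terms is negligible. The other two arms behave in the same way. This proves (c) and (d).

It remains to evaluate $g_1$. Let $\chi_0$ be smooth, with $\chi_0(s)=0$ for $s\le0$ and $\chi_0(s)=1$ for $s\ge\frac14$. Up to an error $O(e^{-H})$ in $L^1(\R)$, the function $\wh{g_1}(\xi)$ equals
\[
2G_0(K\xi)+2e^{-i}\chi_0(\xi/H)\Big(w_+(\xi)\,e\big(-H^2\Phi(\xi/H)\big)-e(-K^2\xi^2/2)\Big).
\]
Apply (S2) to the last two terms. For $x\le K^2H$ their expansions cancel, and so
\[
g_1(x)=(2/K)g_0(x/K)+O(n^{-10}).
\]
The main term has modulus at most $1/8$.

For $x\ge K^2H/2$, the contributions of the first and last terms cancel up to $O(n^{-10})$. So $g_1$ is given by the expansion of the middle term at $x=H\Phi'(s)$. As before, this yields (a), and (b) at the inner end. For $K^2H/2\le x\le H^2$, the amplitude has the form~\eqref{eq:amp} with $v=2\Phi''(s)^{-1/2}$. Indeed, for $s\ge2$ in this range, $1-v$ is $e^{-s}$ times a smooth positive function of $e^{-s}\in[0,1]$, and every $L_j1$ contains a factor $e^{-s}$.

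On $[K^2H/2,K^2H]$, both approximations equal $(2/K)e^{-i}e(x^2/(2K^2)-\frac18)$ up to $O(n^{-10})$, and the same is true of each derivative. Joining their amplitudes and phases by a partition of unity proves (b) at the tip.
\end{proof}

We need to be able to adjust the phases of the chirps. Consider a slow segment, and let $\gamma(t)$ be real and tame, supported within the times of the segment and at distance at least $H^{-A}$ from its ends. To \emph{bend} the chirp by $\gamma$ is to add $E(x)\big(e(T\gamma(x/T))-1\big)$ to $g$. This replaces $E$ by $Ee(T\gamma)$ in (a).

Bending preserves all the conclusions of Lemma~\ref{lem:chirp}. To see this, take a tame cutoff $\chi_1$, supported between the zones and equal to $1$ within some distance $H^{-A'}$ of the support of $\gamma$. Apply Lemma~\ref{lem:line} to $\chi_1Ee(T\gamma)$ and to $\chi_1E$. It shows that $\wh g$ changes by $\approx2\chi_1\cdot(F^*-F)$, where $\chi_1$ is transferred along the segment and $\abs{F^*}=1$. Where $\chi_1\ne1$, the stationary point lies outside the support of $\gamma$, so $F^*=F$. Hence bending merely replaces $F$ by another unimodular function between the frequency zones.

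In the same way, we may bend a fast chirp in frequency, replacing $F$ by $Fe(-T\gamma)$.

\subsection{Filling the zones}

A \emph{source} is a time zone of a segment, a frequency zone of a fast or slow segment, or one half of the frequency zone of an arm. The antipodal copy of a frequency zone of a segment that is not fast is treated together with the zone itself. On each source we complete the function $r$ of Lemma~\ref{lem:chirp} to a series $r+\sum_{j\ne0}c_j\zeta^j$ that is unimodular for $\abs{\zeta}=1$.

Except on the frequency zones of the arms, we use the Bessel expansion
\[
\exp\big(\tfrac12\beta(\zeta-\zeta^{-1})\big)=\sum_{j\in\Z}J_j(\beta)\zeta^j,\qquad J_0(\beta)=r,\quad0<\beta<3,
\]
and keep the terms with $\abs{j}\le M$. We need the following facts~\cite{W}. The function $J_0$ decreases on $[0,3]$ from $1$ to a value below $-\frac14$, and $J_{-j}=(-1)^jJ_j$. For $j\ge1$ we have $\abs{J_j(\beta)}\le(\beta/2)^j/j!$ and
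\[
J_j(\beta)=\frac{(\beta/2)^j}{j!}\prod_{m\ge1}\Big(1-\frac{\beta^2}{z_{j,m}^2}\Big),\qquad z_{j,m}\ge z_{1,m}>3.8 .
\]
Since $\beta^2$ is $1-r$ times a smooth positive function of $r\in[-\frac14,1]$, the function $\log\beta$ is tame. Hence so is $\log J_j(\beta)$ for $0<\abs{j}\le M$.

On the frequency zone of an arm, we use one expansion on each half:
\begin{align*}
\frac{r+\zeta}{1+r\zeta}&=r+(1-r^2)\sum_{j\ge1}(-r)^{j-1}\zeta^j&&\text{where }r\le\tfrac12,\\
\frac{1+y\zeta^{-1}}{1+y\zeta}&=r+y\zeta^{-1}+r\sum_{j\ge1}(-y)^j\zeta^j&&\text{where }r\ge\tfrac12,\quad y=\sqrt{1-r}.
\end{align*}
Here we keep the terms with $j\le H$. The point of this choice is that $-1$ is the only negative exponent.

In all cases the truncated series has modulus $1+O(1/n)$. Each coefficient $c_j$ that occurs satisfies $\abs{c_j}\le1$ and has a tame logarithm.

We now choose $\zeta$. Number the sources by distinct positive integers $\nu\le H^{10}$, and put
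\[
\eta_\nu=H^{-2}(1+\nu H^{-20}),\qquad\sigma=(k+\eta_\nu)d,\qquad h=H^{-25}d .
\]
Here $k$ comes from Lemma~\ref{lem:arr}(i) for a time source and from Lemma~\ref{lem:arr}(ii) for a frequency source, except that $k=0$ for the frequency sources of the arms. Let $D$ be the interval of the source, and let $z_0$ be its left endpoint. For $0\le v\le h$, put
\[
\rho(v)=C\exp\big(-H(v/h-\tfrac12)^2\big),\qquad z(v)=z_0+\int_0^v\rho,
\]
where $C\lesssim1$ is chosen so that $z$ maps $[0,h]$ onto $D$. Then $\log\rho$ is tame, and $\rho\le1/n$ outside $[h/3,2h/3]$. Let $\chi(v)$ be a tame cutoff that equals $1$ on $[h/3,2h/3]$ and is supported in $[h/6,5h/6]$. Define $\psi$ on $D$ by $\psi(z_0)=0$ and $\psi'(z(v))=T(\sigma+v)$.

\emph{Time sources.} Take $\zeta=e(\psi(x))$. For each exponent $j$, put
\[
u=u_0+j(\sigma+v),\qquad\Theta(u)=(u-u_0)\big(z(v)-Tt_0\big)-j\psi(z(v))/T .
\]
Then $\Theta$ is tame, $\Theta'=z-Tt_0$, and $\Theta''=\rho/j$. Let $a$ be $c_je(\alpha)\sqrt{\rho/\abs{j}}$, with $c_j$ and $\alpha$ evaluated at $z(v)$, times a suitable unimodular constant. Define $X_j$ by~\eqref{eq:wave}. Lemma~\ref{lem:burst} gives
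\[
X_j(x)\approx\mathbf 1_D(x)\,c_j\zeta^j\,e(Tu_0x+\alpha(x)).
\]
We add $X_j$ to $B_0$ if the segment is fast, and we add $P_lX_j$ if it has parity $l$.

\emph{Frequency sources.} Take $\zeta=e(\mp\psi(\xi))$, with the lower sign for the two arms that end at $t=1$ and the upper sign otherwise. The same calculation gives functions
\[
X_j(Tt)=T^{-1/2}\chi a\,e\big(T^2u_0t+T\Theta(t)\big),\qquad t=t_0\pm j(\sigma+v),
\]
such that
\[
\wh{X_j}(\xi)\approx\mathbf 1_D(\xi)\,c_j\zeta^j\,e(-Tt_0\xi+\alpha(\xi)).
\]
We add $X_j=P_0X_j+P_1X_j$ if the segment is fast, and we add $2P_{l+j}X_j$ if it has parity $l$. In the latter case, \eqref{eq:parity} and Lemma~\ref{lem:chirp}(d) show that the antipodal zone is completed by the same series, evaluated at $-\zeta$.

For an arm, the terms with $j\ge1$ are supported in the adjacent block. The term with $j=-1$ is supported within the times of the arm, but it has the parity of the other arm. So the conditions omitted in Lemma~\ref{lem:arr}(iii) will not be needed.

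\subsection{Reflecting and filling the gaps}

Each term just added has size $\lesssim T^{-1/2}$ on the other side of the Fourier transform. We now supply its mirror images. Below, $\chi$ and $a$ are transferred from one variable to another by the evident affine maps, and $I$ is the image of $[0,h]$.

\emph{Terms from a time source.} Such a term is a sum of at most two functions $X$, each a constant multiple of $X_j$ or of $e(Tx/2)X_j$. The transform $\wh X$ follows $t=t_0$ and is supported on frequencies that are good for $t_0$. Let $F$ belong to the fast segment $t=u+p$ that occupies these frequencies, and define $Y$ by
\[
\wh Y=-F^2\,\overline{\wh X}.
\]
Then $\wh Y$ follows $t=2(u+p)-t_0$. By Lemma~\ref{lem:line}, $Y\approx Y_0$, where $Y_0$ follows this line and is supported at times occupied by the two last mirrors.

Let $E_l$ belong to the last mirror of parity $l$, say $u=t/4+q$. Then $-E_l^2\overline{Y_0}$ follows the line
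\[
u=2\Big(\frac t4+q\Big)-\Big(\frac{t+t_0}{2}-p\Big)=u_1,
\]
which is horizontal. So its value at $Tt$ is $T^{-1/2}\chi a_1e(T^2u_1t+T\gamma_l(t))$, where $\gamma_l$ is real and tame and $a_1$ is a bounded constant multiple of $a$. Choose $\Theta_l$ on $I$ with $\Theta_l''=\abs{a_1}^2/4$, and put
\[
Z_l(Tt)=T^{-1/2}\chi a_1\,e\big(T^2u_1t+T\Theta_l(t)\big).
\]
Bend the last mirror by a tame function that is supported in $I$ and equals $(\Theta_l-\gamma_l)/2$ on the support of $\chi$. With the bent $E_l$, we have exactly
\[
Z_l=-E_l^2\,\overline{Y_0}.
\]
We add $Y+P_0Z_0+P_1Z_1$.

Apply Lemma~\ref{lem:burst} to $Z_l/2$, with time and frequency interchanged, and use~\eqref{eq:parity}. The modulus of the transform of $P_lZ_l$ is $\approx$ the indicator function of the interval $Tu_1+\Theta_l'(I)$ together with its antipode. We call this interval a \emph{slot}.

\emph{Terms from a frequency source.} Such a term is a sum of at most two functions $P_lX$, where $X$ is $X_j$ or $2X_j$. Let $E$ belong to the segment $u=\pm t/4+q$ that occupies the support of $X$ in parity $l$, and put
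\[
Y=-E^2\,\overline X .
\]
This function follows $u=\pm t/2+2q-u_0$. The transform of $P_lY$ is the sum of the two terms in~\eqref{eq:parity}. By Lemma~\ref{lem:line}, each of them is $\approx$ a function $G$ that follows this line or its antipodal translate, and is supported on frequencies occupied by a last mirror.

Let $F$ belong to that last mirror. Its slope is $\pm1$, so $-F^2\overline G$ follows the vertical line $t=t_1$. Its value at $Tu$ is therefore $T^{-1/2}\chi a_1e(-T^2t_1u-T\gamma_1(u))$, with $\gamma_1$ and $a_1$ as before. Choose $\Theta_1$ with $\Theta_1''=\abs{a_1}^2$, and put
\[
\wh Z(Tu)=T^{-1/2}\chi a_1\,e\big(-T^2t_1u-T\Theta_1(u)\big).
\]
Bend the last mirror within $I$ so that $\wh Z=-F^2\overline G$. We add $P_lY$ and the two functions $Z$. By Lemma~\ref{lem:burst}, $\abs{Z}$ is $\approx$ the indicator function of the slot $Tt_1+\Theta_1'(I)$.

\emph{Choice of the gaps.} The length of each slot is a fixed multiple of $\int\abs{a}^2=\int_D\abs{c_j}^2$. By Lemma~\ref{lem:chirp}(b) and (d), this does not depend on the gaps. By the definition of goodness, each $t_1$ is the beginning of a fast segment, and each $u_1$ is the bottom of a slow segment or its antipode.

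We may therefore define each gap in advance to have the total length of the slots that belong there. This length is $\lesssim1$. We then choose the linear terms of the functions $\Theta_l$ and $\Theta_1$ so that the slots tile the gaps. The coefficients required are $\lesssim1$, so these functions are tame, as was needed above.

\emph{The bends do not interfere.} Every reflection takes place on a segment, over an interval $I$ of times or frequencies that belongs to a source $\nu$ and an exponent $j$. In units of $d$, the distance from a point of $I$ to $\frac12\Z$ lies in
\[
\big[\tfrac12m\eta_\nu,\ \tfrac12m\eta_\nu+2H^{-24}\big].
\]
For a time source, $m=2\abs{j}$ at the first reflection and $m=4\abs{j}$ at the second. For a frequency source, $m=2\abs{j}$ at the first and $m=\abs{j}$ at the second. In particular, $I$ lies at distance at least $H^{-A}$ from the ends of the segment, and hence between its zones.

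Since $m\le4H$, the displayed intervals are disjoint for distinct pairs $(m,\nu)$. So two intervals $I$ on the same axis can meet only if they have the same source and the same $\abs{j}$. Then either both belong to first reflections, and neither involves a bend, or they lie on distinct last mirrors by Lemma~\ref{lem:arr}. Thus a bend alters no reflection other than its own. Finally, reflections in time take place only on slow segments and arms, and reflections in frequency only on fast segments. The change of phase that a bend causes on the opposite side of the Fourier transform therefore alters no reflection either.

\subsection{Conclusion}

Let $B$ be the sum of $B_0$, formed with the bent chirps, and all the terms added in the last two subsections. There are $\lesssim1$ terms, and each is a Schwartz function. We verify~\eqref{eq:goal}.

Consider the points $x\in T^{-1}\Z$ of a fixed parity.
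\begin{itemize}
\item Outside $[0,T)$, all terms are negligible.
\item In a gap, one function $Z$ has modulus $\approx1$ and all other terms are negligible.
\item In a zone of the segment that occupies $x$,
\[
B(x)\approx e(Tu_0x+\alpha(x))\Big(r+\sum_jc_j\zeta^j\Big),
\]
and the right hand side has modulus $1+O(1/n)$.
\item Between the zones of that segment, the terms other than the chirp that are not negligible come in mirror pairs. Hence
\[
B\approx E+\sum_W\big(W-E^2\overline W\big)=E\Big(1+2i\sum_W\operatorname{Im}(\overline EW)\Big).
\]
Here $\abs{E}=1$, and $W$ runs over the relevant functions $Y_0$ from time sources and $X$ from frequency sources. There are $\lesssim1$ of these, each of size $\lesssim T^{-1/2}$. So the modulus of the right hand side differs from $1$ by $\lesssim1/T$, which is negligible.
\end{itemize}
This proves the first part of~\eqref{eq:goal}.

The argument for $\wt B$ is the same. The frequency gaps are filled by the transforms of the terms $P_lZ_l$. The frequency zones and their antipodal copies are completed by the terms from the frequency sources. Between the zones of a fast segment,
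\[
\wt B\approx F+\sum_W\big(W-F^2\overline W\big),
\]
where $W$ runs over the relevant functions $\wh X$ from time sources and $G$ from frequency sources. The modulus of the right hand side again differs from $1$ by $\lesssim1/T$. Everywhere else, $\wt B\approx\wt B_0$, which has modulus $\approx1$.

Thus~\eqref{eq:goal} holds, and Theorem~\ref{thm:2} follows from Lemma~\ref{lem:red}. \qed

\end{document}
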